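\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ob}{ob}
\DeclareMathOperator{\coker}{coker}

\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\frb}{{\mathfrak b}}
\newcommand{\ffrm}{{\mathfrak m}}
\newcommand{\frn}{{\mathfrak n}}
\newcommand{\frp}{{\mathfrak p}}
\newcommand{\frq}{{\mathfrak q}}
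\newcommand{\frt}{{\mathfrak t}}
\newcommand{\frsl}{{\mathfrak{sl}}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\wv}{{\widetilde{v}}}
\newcommand{\rbar}{{\overline{r}}}
\newcommand{\rhobar}{{\overline{\rho}}}
\newcommand{\loc}{{\mathrm{loc}}}

\title{Potential irreducibility of Hida families and Galois deformation spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The automorphy lifting theorems of \cite{SW99, Tho15, ANT20} rest on the connectedness of Galois deformation spaces. We show that a soluble base change can often improve connectedness to irreducibility. Under genericity hypotheses, congruent ordinary representations of unitary type with matching local behaviour become, up to twist, members of a single family. Deformation rings with smooth local conditions become unique factorisation domains, including in residually reducible cases.
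\end{abstract}

\tableofcontents

\section{Introduction}

In this paper, we determine the irreducible components of certain global Galois deformation spaces, once the base field has been replaced by a suitable soluble extension. The basic example is the space of ordinary deformations of a conjugate self-dual representation $\rhobar : G_F \to \GL_n(\overline{\bbF}_l)$, where $F$ is a CM field. When $\rhobar$ is ordinarily automorphic and satisfies the Taylor--Wiles hypotheses, the components of this space are the Hida families attached to $\rhobar$ \cite{Ger19, Tho12}. We are therefore asking when two congruent automorphic representations belong to the same family.

What is available in general is a connectedness statement. A global deformation ring has a presentation with few relations, so its components are joined to each other along large closed subsets. Skinner and Wiles \cite{SW99} used this to carry automorphy from one component to the next, and the same idea drives the work of Thorne \cite{Tho15} and of Allen, Newton and Thorne \cite{ANT20}. It gives no information about the number of components. There are two visible sources of reducibility, namely the components of the local lifting rings and twists by characters of finite order. Our first theorem says that, potentially, there are no others.

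\begin{theorem}\label{thm_intro_families}
Let $F$ be an imaginary CM field, let $n \geq 2$, and let $l \nmid 2n$ be a prime. Let $S$ be a finite set of finite places of $F^+$ which split in $F$, containing the $l$-adic places, and choose a place $\wv$ of $F$ above each $v \in S$. Let $\rho, \rho' : G_F \to \GL_n(\overline{\bbZ}_l)$ be continuous representations, unramified outside $S$, with the same reduction $\rhobar$. Assume the following.
\begin{enumerate}
\item Both representations extend to homomorphisms $G_{F^+} \to \cG_n(\overline{\bbZ}_l)$ with multiplier $\epsilon^{1-n}\delta_{F/F^+}^n$.
\item There is a finite field $k_0$ such that $\SL_n(k_0) \subset \rhobar(G_F) \subset \GL_n(k_0)$. Moreover, $\zeta_l \notin F(\ad\rhobar)$.
\item If $v | l$, then $\rho|_{G_{F_\wv}}$ and $\rho'|_{G_{F_\wv}}$ preserve full flags with the same reduction. The characters $\overline{\psi}_1, \dots, \overline{\psi}_n$ on the graded pieces of this reduction are $k_0$-valued and distinct, and $\overline{\psi}_i \neq \overline{\epsilon}\,\overline{\psi}_j$ for all $i, j$.
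\item If $v \in S$ and $v \nmid l$, then $\rho|_{G_{F_\wv}}$ and $\rho'|_{G_{F_\wv}}$ lie on a common irreducible component of the geometric generic fibre of the lifting ring of $\rhobar|_{G_{F_\wv}}$.
\end{enumerate}
Then there are a soluble CM extension $L/F$ and a character $\theta$ of $G_L$ of $l$-power order such that $\rho|_{G_L}$ and $\rho'|_{G_L} \otimes \theta$ lie on a common irreducible component of the space of ordinary, conjugate self-dual deformations of $\rhobar|_{G_L}$ unramified outside $S$.
\end{theorem}

The first hypothesis holds for the representations attached to regular algebraic, conjugate self-dual, cuspidal automorphic representations \cite{BC11}. We deduce Theorem \ref{thm_intro_families} from a general result, Theorem \ref{thm_main}. It says that after a soluble base change the global deformation ring is flat over the product of the local lifting rings, and has the same irreducible components. When the local conditions are smooth, one gets more.

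\begin{theorem}[Theorem \ref{thm_factorial}]\label{thm_intro_factorial}
Consider one of the following deformation problems with fixed determinant, subject to the hypotheses given in \S\ref{sec_applications}:
\begin{enumerate}
\item ordinary deformations of a conjugate self-dual representation with large image;
\item ordinary, locally Steinberg deformations of a Schur representation with any number of irreducible constituents;
\item unrestricted deformations of a representation of the Galois group of an arbitrary number field.
\end{enumerate}
Let $c \geq 3$. After a soluble base change, both the universal deformation ring and its special fibre are unique factorisation domains which are regular in codimension $c$.
\end{theorem}

In particular, the deformation ring then has no proper quotient of the same dimension. If it surjects onto a Hecke algebra of the expected dimension, then $R = \mathbb{T}$ follows integrally, with no patching.

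The closest precedent known to us is local. B\"ockle, Iyengar and Pa\v{s}k\=unas \cite{BIP23} determined the components of the lifting rings of $l$-adic fields, and proved that they are normal and usually factorial. They bound the singular locus using local duality, which has no comparably explicit global counterpart. Globally, Ramakrishna \cite{Ram02} makes a deformation ring smooth by imposing new conditions at auxiliary primes, and Khare \cite{Kha03} used this to prove $R = \mathbb{T}$ without patching. That procedure discards most of the original deformations, whereas base change keeps all of them. The branches of Hida families over $\bbQ$ are studied in \cite{EPW06}. Thorne's recent work on the residually reducible Fontaine--Mazur conjecture \cite{Tho26} uses a criterion for two points to lie on the same component when they are congruent modulo a sufficiently high power of $l$. Here only a residual congruence is assumed.

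We should also say what is not proved. We make no claim over the original base field. Our local hypotheses are of generic type, while in \cite{ANT20} the residual representation is made locally trivial. Thus our results do not contain the main theorem of that paper, and we claim no new case of the Fontaine--Mazur conjecture.

The proof has two ingredients. The relations of a deformation ring are indexed by a dual Selmer group, and the first ingredient is a construction of cyclic extensions of large $l$-power degree in which this group does not grow. Over such an extension there are many new variables, but no new equations. The second ingredient is a way to force the quadratic part of every equation to have large rank. We express this rank using a Selmer group for a module of the form $\frsl_n^\ast \rtimes \frsl_n$, and control it by multiplying the Frobenius element at the ramified prime by triple commutators.

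Some of the underlying ideas are familiar. Control of Selmer groups in cyclic extensions through the choice of ramified primes is in the spirit of Mazur and Rubin \cite{MR18}. Our reciprocity law is of the type found by R\'edei \cite{Red39} and developed by Smith \cite{Smi17}. That forms of large rank cut out varieties with small singular locus goes back to Birch \cite{Bir62}; see also \cite{AH20}.

The paper is arranged as follows. In \S\ref{sec_selmer} we construct the extensions, working only with Galois cohomology. In \S\ref{sec_deformations} we relate Selmer groups to the quadratic relations of deformation rings. The two are combined in \S\ref{sec_main}, and Theorems \ref{thm_intro_families} and \ref{thm_intro_factorial} are deduced in \S\ref{sec_applications}.

\subsection{Notation}

Throughout, $l$ is an odd prime and $\epsilon$ is the $l$-adic cyclotomic character. We write $\cO$ for the ring of integers of a finite extension of $\bbQ_l$, and $k$ for its residue field. A soluble extension means a tower of cyclic extensions. If $N$ is a finite $G_K$-module, then $K(N)$ is the field that it cuts out. Cochains are continuous and inhomogeneous, and the commutator of two group elements is $[g,h] = ghg^{-1}h^{-1}$.

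The maximal totally real subfield of a CM field $F$ is $F^+$, and $\delta_{F/F^+}$ is the associated quadratic character. The group $\cG_n = (\GL_n \times \GL_1) \rtimes \{1, \jmath\}$ and its multiplier character are as in \cite[\S 2.1]{CHT08}.

\section{Selmer groups}\label{sec_selmer}

Fix a number field $K$ and a finite set $S$ of places of $K$ containing the archimedean and $l$-adic places. In this section a \emph{module} is a finite $\bbF_l[G_K]$-module unramified outside $S$, and dimensions are taken over $\bbF_l$. We set $N^\ast = \Hom(N, \mu_l)$.

A \emph{Selmer structure} on $N$ is a choice of subspaces $\cL_v \subset H^1(K_v, N)$ for $v \in S$. For $v \notin S$ we take $\cL_v$ to be the unramified subspace. We write $\Sel(K,N)$ for the resulting Selmer group, give $N^\ast$ the dual structure $(\cL_v^\perp)$, and set
\[ \chi(N) = \sum_{v \in S} \bigl(\dim \cL_v - \dim H^0(K_v, N)\bigr). \]

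We call an extension $K'/K$ \emph{good} if it is a tower of cyclic extensions of $l$-power degree, each split at the places above $S$ and totally ramified at some other place. Such an extension is linearly disjoint from the maximal extension of $K$ unramified outside $S$. Selmer structures pull back to $K'$, since $S$ splits. If $N$ and $N^\ast$ have no non-zero invariants, the Greenberg--Wiles formula \cite[8.7.9]{NSW08} reads
\begin{equation}\label{eqn_GW}
\dim \Sel(K', N) - \dim \Sel(K', N^\ast) = [K':K]\,\chi(N).
\end{equation}

\subsection{A reciprocity law}

We first recall a standard construction.

\begin{lemma}\label{lem_CFT}
Let $\Sigma \supset S$ be a finite set such that $\cO_{K,\Sigma}$ has trivial class group, and let $D$ be a power of $l$. Suppose that $\frq \notin \Sigma$ splits completely in $K(\mu_D, (\cO_{K,\Sigma}^\times)^{1/D})$. Then there is a cyclic extension of $K$ of degree $D$ which is split at $\Sigma$, totally ramified at $\frq$, and unramified elsewhere.
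\end{lemma}

\begin{proof}
The maximal abelian extension of conductor dividing $\frq$ in which $\Sigma$ splits has Galois group $k(\frq)^\times/\cO_{K,\Sigma}^\times$, and this is also its inertia group at $\frq$. By hypothesis it has a cyclic quotient of order $D$.
\end{proof}

Let $a$ and $b$ be cocycles representing classes in $\Sel(K,N)$ and $\Sel(K,N^\ast)$. The local invariants of $a \cup b$ all vanish, so there is a cochain $e_{a,b} : G_K \to \mu_l$ with $de_{a,b} = a \cup b$. We always choose representing cocycles linearly, and the cochains $e_{a,b}$ bilinearly. We write $\mu_l$ additively. If $H \subset G_K$ is a subgroup acting trivially on $N$ and $\mu_l$, then for $g, h \in H$ and $c \in [H,H]$ we have
\begin{equation}\label{eqn_commutator}
\begin{split}
e_{a,b}([g,h]) &= \langle a(h), b(g)\rangle - \langle a(g), b(h) \rangle, \\
e_{a,b}(gc) &= e_{a,b}(g) + e_{a,b}(c).
\end{split}
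\end{equation}

\begin{lemma}\label{lem_reciprocity}
Suppose that $H^0(K,N) = 0$. Let $\Sigma \supset S$ be a finite set such that $e_{a,b}$ factors through $G_{K,\Sigma}$. Let $K'/K$ be a non-trivial cyclic extension of $l$-power degree which is split at $\Sigma$, totally ramified at $\frq \notin \Sigma$, and unramified elsewhere. Let $\sigma$ generate $\Gal(K'/K)$, and let $\phi$ be a Frobenius element at $\frq$. If
\[ \res a \in (\sigma - 1)\Sel(K', N) \quad\text{and}\quad b(\phi) = 0, \]
then $e_{a,b}(\phi) = 0$.
\end{lemma}

\begin{proof}
Write $\res a = (\sigma - 1)A$ with $A \in \Sel(K',N)$. Let $\kappa : \Gal(K'/K) \to \bbF_l$ be the homomorphism sending $\sigma$ to $1$. Let $N_2 = N \oplus N$, with action $g(x,y) = (gx, gy + \kappa(g)gx)$. The class $(\res a, -A) \in H^1(K', N_2)$ is $\sigma$-invariant. Since $H^0(K', N_2) = 0$, it descends to $K$, where it can be represented by a cocycle of the form $(a, a')$. Then $da' = -\kappa \cup a$, and $a'|_{G_{K'}}$ represents $-A$. It follows that
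\[ z = a' \cup b - \kappa \cup e_{a,b} \]
is a $2$-cocycle with values in $\mu_l$. We compute its local invariants.

At $v \in \Sigma$ the character $\kappa$ vanishes and $a'$ is a cocycle with class in $\cL_v$, so the invariant is $0$. At $v \notin \Sigma \cup \{\frq\}$ the cocycle $z$ is inflated from $\widehat{\bbZ}$, so the invariant is again $0$. Hence the invariant at $\frq$ is $0$. On the decomposition group at $\frq$ the cocycle $b$ vanishes, so $e_{a,b}$ is an unramified homomorphism and $z = -\kappa \cup e_{a,b}$. As $\kappa$ is ramified at $\frq$, this forces $e_{a,b}(\phi) = 0$.
\end{proof}

\subsection{Choice of extensions}

\begin{definition}\label{def_positive}
A module $M$ with a Selmer structure is \emph{positive} if the following conditions hold.
\begin{enumerate}
\item $H^0(K,M) = 0$ and $\zeta_l \notin K(M)$.
\item There are pairwise non-isomorphic simple modules $N_1, \dots, N_s$, with Selmer structures stable under the fields $k_i = \End_{G_K}(N_i)$, such that $\chi(N_i) > 0$ for each $i$.
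\item There is an isomorphism $\bigoplus_i N_i^{m_i} \to M$ which carries the local conditions of the source into those of $M$.
\end{enumerate}
\end{definition}

A good extension preserves positivity, and multiplies each $\chi(N_i)$ by its degree.

For the rest of this section $M$ is a positive module with a $G_K$-equivariant Lie bracket such that $[M,M] = M$. It acts on $M^\ast$ by the rule $\langle [x, \alpha], y\rangle = -\langle \alpha, [x,y]\rangle$. If $u$ is a cocycle with class in $\Sel(K, M^\ast)$, we let $E_u$ be the module $M^\ast \oplus M$ with action
\[ g(\alpha, x) = (g\alpha - [gx, u(g)],\, gx). \]
It is an extension of $M$ by $M^\ast$, and it is self-dual under the invariant pairing
\[ \langle (\alpha,x), (\beta,y)\rangle = \langle \alpha, y\rangle + \langle \beta, x\rangle. \]
We call a Selmer structure on $E_u$ \emph{compatible} if each of its local conditions is isotropic and maps onto the corresponding local condition of $M$. In that case, a local class of $M^\ast$ satisfying the condition for $E_u$ lies in $\cL_v^\perp$. Consequently
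\begin{equation}\label{eqn_kernel}
\dim \ker\bigl(\Sel(K,E_u) \to \Sel(K,M)\bigr) \leq \dim \Sel(K,M^\ast).
\end{equation}

Let $\Gamma = \Gal(K(M, \mu_l)/K)$ and $\nu = \dim \Sel(K, M^\ast)$. We define
\begin{gather*}
m = 2\nu + 4\dim M + 1, \qquad c_1 = s + \dim M + \sum_i \dim H^1(\Gamma, N_i), \\
c_2 = c_1 + m + 2m\, l^\nu \dim M.
\end{gather*}
The constant $c_1$ is unchanged by a good extension. So are $m$ and $c_2$, if the extension preserves $\nu$.

\begin{proposition}\label{prop_extensions}
Let $D > 1$ be a power of $l$.
\begin{enumerate}
\item Suppose that $\chi(N_i) \geq c_1$ for all $i$. Then there is a good cyclic extension $K'/K$ of degree $D$ such that $\res : \Sel(K,M^\ast) \to \Sel(K',M^\ast)$ is bijective.
\item Suppose that $\chi(N_i) \geq c_2$ for all $i$. For each non-zero class in $\Sel(K,M^\ast)$, fix a representing cocycle $u$ and a compatible Selmer structure on $E_u$. Then the extension in (1) can be chosen so that, for every such $u$, the image of $\Sel(K',E_u)$ in $\Sel(K',M)$ has codimension at least $D - m$.
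\end{enumerate}
\end{proposition}

\begin{proof}
We will construct an element $\phi \in G_K$, and then take $K'$ to be ramified at a single prime whose Frobenius element is close to $\phi$.

\emph{Step 1: independence of classes.} Let $\Omega$ be the absolute Galois group of $K(M, \mu_{l^\infty}, (K^\times)^{1/l^\infty})$. Let $N$ be one of the modules $N_i$, $N_i^\ast$. By Definition \ref{def_positive}(1), it is isomorphic to neither $\bbF_l$ nor $\mu_l$. The group $G_{K(M,\mu_l)}/\Omega$ is an extension of an abelian group on which $G_K$ acts trivially by one on which it acts through $\epsilon$. It therefore has no non-zero equivariant homomorphism to $N$. It follows that the kernel of $H^1(K,N) \to \Hom(\Omega, N)$ is $H^1(\Gamma, N)$.

The normal subgroup $\Gal(K(M,\mu_l)/K(M))$ of $\Gamma$ has order prime to $l$. It acts trivially on each $N_i$ and has no invariants in $N_j^\ast$. Hence $H^1(\Gamma, N_j^\ast) = 0$ and $N_i \not\cong N_j^\ast$ for all $i, j$.

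Set $U_i = \Sel(K, N_i^\ast)$. Let $X_i \subset \Sel(K,N_i)$ be a $k_i$-linear complement to the classes inflated from $\Gamma$. We claim that the evaluation map
\begin{equation}\label{eqn_evaluation}
\Omega \to \prod_i \Hom_{k_i}(X_i, N_i) \times \prod_i \Hom_{k_i}(U_i, N_i^\ast)
\end{equation}
is surjective. Its image is a submodule of a semisimple module. If it were proper, it would be killed by a non-zero equivariant map to some $N_i$ or $N_i^\ast$. Such a map is evaluation at a non-zero element of $X_i$ or $U_i$, and no such element vanishes on $\Omega$. This proves the claim.

Let $\Omega_0 \subset \Omega$ be the common kernel of the classes in all the $U_i$. Since $\Sel(K,M^\ast) \subset \bigoplus_i U_i^{m_i}$, the group $\Omega_0$ acts trivially on every $E_u$.

\emph{Step 2: commutators.} By (\ref{eqn_GW}) we have $\dim X_i \geq \dim U_i + s + \dim M$. Using (\ref{eqn_evaluation}), choose $\phi \in \Omega_0$ with the following property:
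\begin{itemize}
\item[(a)] For each $i$, the map $X_i \to N_i$, $x \mapsto x(\phi)$, is surjective.
\end{itemize}
Its kernel $X_i^0$ has dimension at least $\dim U_i + s$. Multiplying $\phi$ by an element of $[\Omega,\Omega]$ changes neither (a) nor $X_i^0$. We claim that in this way we can also arrange:
\begin{itemize}
\item[(b)] For each $i$ and each non-zero $w \in U_i$, there is $x \in X_i^0$ with $e_{w,x}(\phi) \neq 0$.
\end{itemize}
By (\ref{eqn_commutator}), evaluation of the cochains $e_{w,x}$ defines a homomorphism from $[\Omega,\Omega]$ to a finite group of tuples of bilinear forms. Fix $w \in U_i - \{0\}$, and choose $g \in \Omega$ with $w(g) \neq 0$. For $h \in \Omega_0$ we have
\[ e_{w,x}([g,h]) = -\langle w(g), x(h)\rangle. \]
By (\ref{eqn_evaluation}), every $\bbF_l$-linear functional on $X_i^0$ arises in this way for some $h$. So if we choose an element uniformly at random in the image of $[\Omega,\Omega]$, then (b) fails at $w$ with probability $|X_i^0|^{-1}$. The claim follows, because $\sum_i |U_i|/|X_i^0| \leq s\, l^{-s} < 1$.

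\emph{Step 3: triple commutators.} This step is needed only for part (2). Call one of the fixed cocycles $u$ \emph{degenerate} if the image of $\Sel(K,E_u)$ in $\Sel(K,M)$ has codimension less than $m$.

For each degenerate $u$, choose $g_u \in \Omega$ with $u(g_u) \neq 0$. Since $[M,M] = M$, there are inclusions of summands $\iota : N_i \to M$ and $\iota' : N_{i'} \to M$, and elements $\xi \in N_i$ and $\xi' \in N_{i'}$, such that
\begin{equation}\label{eqn_triple}
\langle u(g_u), [\iota \xi, \iota' \xi']\rangle \neq 0.
\end{equation}
Choose $x_1, \dots, x_m \in X_i$ and $y_1, \dots, y_m \in X_{i'}$ such that $\iota x_j$ and $\iota' y_j$ lift to classes $\widetilde{x}_j, \widetilde{y}_j \in \Sel(K, E_u)$. We make these choices one at a time, so that all the classes chosen in any given $X_i$, as $u$ varies, are linearly independent over $k_i$. This is possible: the lifting condition defines a subspace of codimension less than $m$, fewer than $2m\,l^\nu$ classes are chosen in all, and $\dim X_i > m + 2m\,l^\nu \dim M$.

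Fix a degenerate $u$ and an index $j$. By (\ref{eqn_evaluation}) there is $h \in \Omega_0$ at which $x_j$ takes the value $\xi$ and every other chosen class vanishes. Similarly there is $h' \in \Omega_0$ at which $y_j$ takes the value $\xi'$ and every other chosen class vanishes. Set
\[ c = [g_u, h], \qquad \gamma_{u,j} = [c, h'] \in [\Omega_0, \Omega_0]. \]
Let $u_1$ be any degenerate cocycle, and let $\widetilde{z}$ be a cocycle in $E_{u_1}$ with image $z$ in $M$. Since $\Omega_0$ is normal and acts trivially on $E_{u_1}$, we have
\[ \widetilde{z}(c) = (g_u - 1)\widetilde{z}(h) = (-[z(h), u_1(g_u)],\, 0). \]
Now apply (\ref{eqn_commutator}) with $H = \Omega_0$. We find that all the cochains $e_{\widetilde{x},\widetilde{y}}$ attached to chosen pairs vanish at $\gamma_{u,j}$, except for the one attached to the pair $(\widetilde{x}_j, \widetilde{y}_j)$ belonging to $u$. That one takes the value $\langle [\iota\xi, u(g_u)], \iota'\xi'\rangle$, which is non-zero by (\ref{eqn_triple}).

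Thus, by multiplying $\phi$ by powers of the $\gamma_{u,j}$, we can add an arbitrary diagonal matrix to the matrix $(e_{\widetilde{x}_j, \widetilde{y}_{j'}}(\phi))_{j,j'}$, independently for each $u$. Any square matrix can be made invertible by adding a diagonal matrix, so we can arrange:
\begin{itemize}
\item[(c)] For each degenerate $u$, the $m \times m$ matrix $(e_{\widetilde{x}_j, \widetilde{y}_{j'}}(\phi))_{j,j'}$ is invertible.
\end{itemize}
Properties (a) and (b) are not disturbed, because the $\gamma_{u,j}$ lie in $[\Omega_0,\Omega_0]$ and the classes in $U_i$ vanish on $\Omega_0$.

\emph{Step 4: proof of (1).} Choose a finite Galois extension $K_1/K$, containing $K(M,\mu_l)$, through whose Galois group all our cocycles and cochains factor. Choose $\Sigma$ as in Lemma \ref{lem_CFT}, containing the primes ramified in $K_1$. Choose a prime $\frq \notin \Sigma$ with a Frobenius element that agrees with $\phi$ on $K_1(\mu_D, (\cO_{K,\Sigma}^\times)^{1/D})$. Since $\phi \in \Omega$, Lemma \ref{lem_CFT} gives a good cyclic extension $K'/K$ of degree $D$, split at $\Sigma$ and ramified only at $\frq$. Let $\sigma$ generate its Galois group.

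If $N$ is any of our modules, then $H^0(K',N) = 0$. So $\Sel(K',N)^\sigma$ embeds in the group of classes in $H^1(K,N)$ satisfying the local conditions away from $\frq$. Take $N = N_i^\ast$. By reciprocity, any such class is orthogonal at $\frq$ to $X_i$. By (a), $X_i$ surjects onto the unramified classes at $\frq$, so the class is itself unramified at $\frq$. This shows that $\Sel(K',N_i^\ast)^\sigma = U_i$.

By (b) and Lemma \ref{lem_reciprocity}, no non-zero element of $U_i$ lies in $(\sigma - 1)\Sel(K',N_i^\ast)$. A nilpotent operator whose image meets its kernel trivially is zero. Therefore $\Sel(K',N_i^\ast) = U_i$. Every class in $\Sel(K',M^\ast)$ thus comes from $\bigoplus_i U_i^{m_i}$. Since $S$ splits in $K'$, it comes from $\Sel(K,M^\ast)$. This proves (1).

\emph{Step 5: proof of (2).} Fix $u$, write $\chi = \chi(M)$, and set
\[ V = \Sel(K',E_u), \qquad V_0 = \Sel(K,E_u) \subset V^\sigma, \qquad W = V^\sigma \cap (\sigma - 1)V. \]
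Relaxing the condition at $\frq$ shows that $\dim V^\sigma/V_0 \leq \dim E_u = 2\dim M$. By (\ref{eqn_GW}) and (\ref{eqn_kernel}), we have $\dim V_0 \leq \chi + 2\nu$. We claim that $\dim W \leq \chi - 1$.

If $u$ is not degenerate, then $\dim V_0 \leq \chi + 2\nu - m$, and the claim follows. Suppose that $u$ is degenerate. By (c), the functionals $a \mapsto e_{a,b}(\phi)$ on $V_0$, for $b$ in the span of the $\widetilde{y}_j$, form a space of dimension $m$. Those with $b(\phi) = 0$ form a subspace of dimension at least $m - 2\dim M$. By Lemma \ref{lem_reciprocity}, they vanish on $W \cap V_0$. Hence
\[ \dim W \leq (\chi + 2\nu) - (m - 2\dim M) + 2\dim M = \chi - 1. \]

The module $(\sigma - 1)V$ has socle $W$ and is killed by $(\sigma-1)^{D-1}$. Therefore
\[ \dim V \leq \dim V^\sigma + (D-1)\dim W \leq D\chi - D + m. \]
On the other hand, $\dim \Sel(K',M) \geq D\chi$ by (\ref{eqn_GW}). This proves (2).
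\end{proof}

\section{Deformations}\label{sec_deformations}

Let $K$ and $S$ be as before, and let $n \geq 2$ with $l \nmid n$. Let $G$ be $\GL_n$ or $\cG_n$; in both cases $\SL_n$ is a normal subgroup. We fix the following data:
\begin{itemize}
\item A continuous homomorphism $\rbar : G_{K,S} \to G(k)$. We set $M = \frsl_n(k)$, with the adjoint action, and assume that $H^0(K,M) = 0$ and $\zeta_l \notin K(M)$.
\item A lift $\tau : G_{K,S} \to (G/\SL_n)(\cO)$ of the image of $\rbar$. All liftings, local or global, are required to have image $\tau$ in $G/\SL_n$. Conjugation of liftings over $A$ means conjugation by $\widehat{\SL}_n(A) = \ker(\SL_n(A) \to \SL_n(k))$.
\item A set $T \subset S$ of finite places. We write $R_\loc$ for the completed tensor product over $\cO$ of the universal lifting rings at the places of $T$.
\item For each $v \in S - T$, a \emph{smooth} local deformation problem $\cD_v$. This means a closed, conjugation-invariant subfunctor of the lifting functor which is formally smooth over $\cO$.
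\end{itemize}
We call this collection $\cS$. Let $R_\cS$ be the $R_\loc$-algebra classifying conjugacy classes of tuples $(r, (\alpha_v)_{v \in T})$, where $r$ is a lifting of $\rbar$ to $G_{K,S}$ of type $\cD_v$ at each $v \in S - T$, and $\alpha_v \in \widehat{\SL}_n(A)$. The $R_\loc$-algebra structure is given by the liftings $\alpha_v^{-1} r|_{G_{K_v}} \alpha_v$ (cf.\ \cite[\S 2.2]{CHT08}). If $T$ is empty, then $R_\loc = \cO$ and $R_\cS$ is the universal deformation ring.

We give $M$ the Selmer structure in which $\cL_v$ is the tangent space of $\cD_v$ for $v \in S - T$, and $\cL_v = 0$ for $v \in T$. In this section we use the trace to identify $M^\ast$ with $\Hom_k(M, k(1))$, so that pairings are $k$-bilinear.

Suppose that $K'/K$ is a finite extension in which $S - T$ splits, and which is linearly disjoint from $K(M,\mu_l)$. Transport of structure then gives a problem $\cS_{K'}$ over $K'$. If $K'/K$ is good, its Selmer structure is the pullback of that of $\cS$.

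\subsection{Local conditions for $E_u$}

Let $x$ be a local or global cocycle in $M$. We write $r_x = (1 + tx)\rbar$ for the corresponding lifting to $k[t]/(t^2)$. We write $M_x = M \oplus tM$ for its adjoint module, with action
\[ g \cdot (y + tz) = gy + t(gz + [x(g), gy]). \]
Its dual is $M^\ast \oplus tM^\ast$, with action given by the same formula; the pairing is the coefficient of $t$.

Suppose that the class of $x$ at $v$ lies in $\cL_v$. We define $\cL_v(x) \subset H^1(K_v, M_x)$ to be the tangent space of $\cD_v$ at $r_x$ if $v \in S - T$, zero if $v \in T$, and the unramified subspace if $v \notin S$. In each case $t\cL_v \subset \cL_v(x)$.

Now let $u$ be a cocycle with class in $\Sel(K,M^\ast)$. If $u + tw$ is a cocycle in $M_x^\ast$, then
\begin{equation}\label{eqn_xtilde}
\widetilde{x} = (w - [x,u],\, x)
\end{equation}
is a cocycle in $E_u$, where the bracket is taken pointwise. We define a Selmer structure on $E_u$ as follows. For $v \in S - T$, we take the $k$-span of the classes (\ref{eqn_xtilde}) for which $x$ has class in $\cL_v$ and $u + tw$ has class in $\cL_v(x)^\perp$. For $v \in T$, we take the image of $H^1(K_v, M^\ast)$.

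This construction has an invariant meaning. The pair $(\rbar, u)$ defines a homomorphism to $M^\ast \rtimes (G(k) \times \bbF_l^\times)$. The module $E_u$ is its adjoint action on the Lie algebra of $\frsl_n^\ast \rtimes \SL_n$, and $\widetilde{x}$ is the tangent vector of the deformation $(r_x, u + tw)$. Conjugating this deformation conjugates $r_x$ and changes $u + tw$ by a coboundary. So the definition is independent of the choice of decomposition groups, and commutes with good extensions.

\begin{lemma}\label{lem_compatible}
This Selmer structure on $E_u$ is compatible.
\end{lemma}

\begin{proof}
The assertion is clear at $v \in T$, so let $v \in S - T$. Set $B = k[t_1,t_2]/(t_1^2,t_2^2)$.

Let $x$ have class in $\cL_v$. Two liftings in $\cD_v(B)$ which agree modulo $t_1t_2$ differ by a cocycle with class in $\cL_v$. So multiplication by $t$ induces an injection
\[ H^1(K_v,M)/\cL_v \to H^1(K_v,M_x)/\cL_v(x). \]
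By local duality, $\cL_v(x)^\perp \to \cL_v^\perp$ is surjective. Hence a suitable $w$ exists, and the local condition maps onto $\cL_v$.

For isotropy, let $\widetilde{x}$ and $\widetilde{y}$ arise from pairs $(x,w_x)$ and $(y,w_y)$ as above. Since $\cD_v$ is smooth, $(1 + t_1x + t_2y)\rbar$ lifts from $B/(t_1t_2)$ to an element of $\cD_v(B)$. Write this element in the two forms
\[ \bigl(1 + t_2(y + t_1z_1)\bigr)(1 + t_1x)\rbar = \bigl(1 + t_1(x + t_2z_2)\bigr)(1 + t_2y)\rbar. \]
Then $z_1 = z_2 + [x,y]$. The cocycles $y + tz_1$ and $x + tz_2$ have classes in $\cL_v(x)$ and $\cL_v(y)$, respectively.

When evaluating a $2$-cochain at $(g,h)$, we abbreviate $f(g)$ to $f$ and $gf(h)$ to $f'$. The cup products $(u + tw_x) \cup (y + tz_1)$ and $(x + tz_2) \cup (u + tw_y)$ are coboundaries. They are given by
\[ \theta_1 = \langle w_x, y'\rangle + \langle u, z_1' + [x,y']\rangle, \qquad \theta_2 = \langle w_y' + [y,u'], x\rangle + \langle u', z_2\rangle. \]
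Since $z_1(gh) = z_1 + z_1' + [x,y']$, the coboundary of the $1$-cochain $\langle u, z_1\rangle$ is
\[ \theta_3 = -\langle u, z_1'\rangle - \langle u', z_1\rangle - \langle u + u', [x,y']\rangle. \]
Adding these, and using $z_1 = z_2 + [x,y]$, gives
\[ \theta_1 + \theta_2 + \theta_3 = \langle w_x, y'\rangle + \langle w_y', x\rangle - \langle u', [x,y']\rangle. \]
On the other hand,
\[ \widetilde{x} \cup \widetilde{y} = \langle w_x - [x,u], y'\rangle + \langle w_y' - [y',u'] - [y',u], x\rangle, \]
which simplifies to the same expression. So $\widetilde{x} \cup \widetilde{y}$ is a coboundary.
\end{proof}

\subsection{Quadratic relations}

Let $\frt$ be the tangent space of $R_\cS/\ffrm_{R_\loc}R_\cS$, and let $g = \dim_k \frt$. Forgetting the framings gives a surjection $\frt \to \Sel(K,M)$, which is bijective if $T$ is empty. Set $U = \Sel(K,M^\ast)$.

\begin{proposition}\label{prop_presentation}
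There is a presentation
\[ R_\cS \cong R_\loc\llbracket X_1, \dots, X_g\rrbracket/(f_j)_j, \]
with relations indexed by a $k$-basis $(u_j)$ of $U$, which has the following properties. The image of $f_j$ in $k\llbracket X \rrbracket$ lies in $(X)^2$. Let $q_j$ denote its quadratic part. If $u = \sum_j \lambda_ju_j$ is non-zero, then the rank of $q_u = \sum_j \lambda_jq_j$ is at least the $k$-codimension of the image of $\Sel(K,E_u)$ in $\Sel(K,M)$.
\end{proposition}

\begin{proof}
We recall the usual obstruction theory in the form that we need. For a module $N$ with a Selmer structure, set
\[ C(N) = \coker\Bigl(H^1(K,N) \to \bigoplus_v H^1(K_v,N)/\cL_v\Bigr). \]
By Poitou--Tate duality \cite[8.6.7, 8.6.10]{NSW08}, $\Sel(K,N^\ast)$ surjects onto the dual of $C(N)$, and the kernel consists of the everywhere locally trivial classes. An everywhere locally trivial class in $H^1(K,M^\ast)$ is inflated from $\Gal(K(M,\mu_l)/K)$. It therefore vanishes, because $\zeta_l \notin K(M)$. So $U$ is dual to $C(M)$, and $H^2(K,M)$ injects into $\prod_v H^2(K_v,M)$.

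Let $B \to A$ be a surjection of Artinian local $R_\loc$-algebras with residue field $k$, whose kernel $J$ is killed by $\ffrm_B$. Let $(r,(\alpha_v))$ be an $A$-point of $R_\cS$. For each $v$, choose a lift $r_v$ of $r|_{G_{K_v}}$ to $B$. We take it to be unramified if $v \notin S$, and of type $\cD_v$ if $v \in S - T$. If $v \in T$, we take the conjugate, by a lift of $\alpha_v$, of the lifting given by $R_\loc \to B$.

Since local lifts exist everywhere, there is a global lift $r_B : G_K \to G(B)$. Write $r_B|_{G_{K_v}} = (1 + c_v)r_v$. The tuple $(c_v)$ defines an element
\[ \ob \in C(M) \otimes_k J = \Hom_k(U,J). \]
It is independent of the choices and functorial in $B \to A$. It vanishes exactly when the given point lifts to $B$.

Let $P = R_\loc\llbracket X_1, \dots, X_g\rrbracket$, with maximal ideal $\frn$. Choose a surjection $P \to R_\cS$ of $R_\loc$-algebras. Its kernel $I$ is contained in $\frn^2 + \ffrm_{R_\loc}P$. For large $e$, the kernel of $P/(\frn I + \frn^e) \to P/(I + \frn^e)$ is $I/\frn I$, so we obtain a map $\ob : U \to I/\frn I$.

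This map is surjective. Indeed, the map $R_\cS \to P/(I + \frn^e)$ lifts to the quotient $B'$ of $P/(\frn I + \frn^e)$ by $\ob(U)$. The resulting map $P \to B'$ differs from the natural one by an $R_\loc$-derivation into a module killed by $\frn$. Such a derivation vanishes on $I$, so $I$ maps to zero in $B'$. We may therefore take $f_j$ to be a lift of $\ob(u_j)$.

Now let $B = k[t_1,t_2]/(t_1^2,t_2^2)$ and $A = B/(t_1t_2)$, with $R_\loc$ acting through $k$. An $A$-point of $R_\cS$ is a pair $x, y \in \frt$; write $\ob(x,y) \in C(M)$ for its obstruction. By functoriality, the bilinear form attached to $q_u$ is
\[ (x,y) \mapsto \langle u, \ob(x,y)\rangle. \]
It remains to show that if $x$ lies in the radical of this form, then its image in $\Sel(K,M)$ lifts to $\Sel(K,E_u)$. We write $x$ also for the underlying cocycle.

Consider the map $C(M) \to C(M_x)$ induced by multiplication by $t = t_1$, and let $(c_v)$ represent an element of its kernel. Then there is a global cocycle $Y$ in $M_x$ such that $Y_v = Y|_{G_{K_v}} - t_1c_v$ has class in $\cL_v(x)$ for every $v$. The global lifting $(1 + t_2Y)r_x$ agrees modulo $t_1t_2$ with each of the local liftings $(1 + t_2Y_v)r_x$. The latter are of the type prescribed above; for $v \in T$, the coboundary $Y_v$ supplies the framing. These liftings therefore define an $A$-point $(x,y)$ with $\ob(x,y) = (c_v)$.

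Since $x$ lies in the radical, $u$ vanishes on the kernel of $C(M) \to C(M_x)$. So it extends to a functional on $C(M_x)$. By duality, $u$ lifts to a class $u + tw \in \Sel(K,M_x^\ast)$. The cocycle (\ref{eqn_xtilde}) then gives the required element of $\Sel(K,E_u)$.
\end{proof}

\section{Irreducibility}\label{sec_main}

We need one lemma from commutative algebra.

\begin{lemma}\label{lem_quadrics}
Let $c \geq 3$, and let $\overline{f}_1, \dots, \overline{f}_e \in (X)^2 \subset k\llbracket X_1, \dots, X_g\rrbracket$ have quadratic parts $q_1, \dots, q_e$. Suppose that every non-trivial $k$-linear combination of the $q_j$ has rank at least $e(2e + c)$. Let $A$ be a complete Noetherian local ring whose residue field contains $k$. Let $f_j \in A\llbracket X\rrbracket$ lift $\overline{f}_j$, and set $B_A = A\llbracket X\rrbracket/(f_1, \dots, f_e)$. Then:
\begin{enumerate}
\item $B_A$ is flat over $A$, and it is a domain if $A$ is a domain.
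\item If $A$ is $k$ or $\cO$, then $B_A$ is a complete intersection of dimension $\dim A + g - e$. It is regular in codimension $c$, and is a unique factorisation domain.
\end{enumerate}
\end{lemma}

\begin{proof}
We can assume that $e \geq 1$. Every non-trivial $\overline{k}$-linear combination of the $q_j$ has rank at least $2e + c$. Indeed, the Galois conjugates of its coefficient vector span a subspace defined over $k$. So some non-zero $k$-rational vector is a combination of at most $e$ of these conjugates, and rank is subadditive.

Let $Z \subset \mathbb{A}^g$ be the locus where the Jacobian matrix of $(q_j)$ has rank less than $e$. It is the union of the radicals of the forms in a family parametrised by $\mathbb{P}^{e-1}$. Thus
\[ \dim Z \leq (e - 1) + g - (2e + c) = g - e - c - 1. \]
Outside $Z$, the scheme $q_1 = \dots = q_e = 0$ is smooth of dimension $g - e$. It is therefore a complete intersection, and it is geometrically normal by Serre's criterion. Being a cone, it is geometrically integral.

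Let $k'/k$ be any field extension. Since the $q_j$ form a regular sequence, so do the $\overline{f}_j$ in $k'\llbracket X\rrbracket$, and the associated graded ring of $B_{k'}$ is $k'[X]/(q_1, \dots, q_e)$. In particular $B_{k'}$ is a domain. The flatness of $B_A$ follows from \cite[Corollary to Theorem 22.5]{Mat89}.

Choose a set $\mathcal{B}$ of monomials forming a basis of $k[X]/(q_1, \dots, q_e)$. The natural map $\prod_{\mathcal{B}} A \to B_A$ is bijective when $A$ is a field. By flatness and d\'evissage it is bijective when $A$ is Artinian, and by passage to the limit it is bijective in general.

If $A$ is a domain, it admits an injective local homomorphism to a complete discrete valuation ring $V$. By the previous paragraph, $B_A$ embeds in $B_V$. A uniformiser of $V$ is a non-zero-divisor in the Noetherian local ring $B_V$ and generates a prime ideal there. So $B_V$ is a domain, and (1) follows.

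In case (2), the ring $B_A$ is a complete intersection of the stated dimension. It is regular at every prime not containing all the $e \times e$ minors of $(\partial f_j/\partial X_i)$ \cite[Theorem 30.4]{Mat89}. Modulo $\ffrm_A$, these minors have no terms of degree less than $e$, and their terms of degree $e$ are the minors defining $Z$. So the singular locus has dimension at most $\dim A + \dim Z$, and hence codimension greater than $c$. Finally, a local complete intersection which is regular in codimension $3$ is a unique factorisation domain \cite[Exp.\ XI, Corollaire 3.14]{SGA2}.
\end{proof}

\begin{theorem}\label{thm_main}
Let $\cS$ be as in \S\ref{sec_deformations}, and suppose that $M$ is positive. Let $c \geq 3$. Then there is a good extension $K'/K$ with the following properties, where $R' = R_{\cS_{K'}}$ and $R'_\loc$ is the corresponding product of local lifting rings.
\begin{enumerate}
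\item $R'$ is flat over $R'_\loc$. The closed fibre is a complete intersection, regular in codimension $c$, and a unique factorisation domain.
\item For every local homomorphism from $R'_\loc$ to a complete Noetherian local domain $A$, the ring $R' \widehat{\otimes}_{R'_\loc} A$ is a domain. In particular, $\frp \mapsto \frp R'$ is a bijection from the minimal primes of $R'_\loc$ to those of $R'$.
\item If $T$ is empty, then $R'$ is a unique factorisation domain, regular in codimension $c$, of dimension $1 + [K':K]\,\chi(M)/[k:\bbF_l]$.
\end{enumerate}
\end{theorem}

\begin{proof}
The Lie algebra $\frsl_n(k)$ is perfect, since $l$ is odd. We make three good extensions in succession.

First, by Lemma \ref{lem_CFT}, we can assume that $\chi(N_i) \geq c_1$ for all $i$. Next we apply Proposition \ref{prop_extensions}(1) with $D \geq c_2$. This leaves $\nu$, $m$ and $c_2$ unchanged, so we can assume that $\chi(N_i) \geq c_2$ for all $i$. Finally we apply Proposition \ref{prop_extensions}(2) to the Selmer structures of Lemma \ref{lem_compatible}. We obtain an extension $K'$ whose degree $D$ is as large as we please.

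Every class in $\Sel(K',M^\ast)$ is a restriction from $K$. So Proposition \ref{prop_presentation}, applied over $K'$, presents $R'$ with $e = \nu/[k:\bbF_l]$ relations. Every non-trivial combination of their quadratic parts has rank at least $(D - m)/[k:\bbF_l]$. Since $e$ and $m$ do not depend on $D$, Lemma \ref{lem_quadrics} applies once $D$ is large. The assertion about minimal primes follows from flatness and the case $A = R'_\loc/\frp$. The dimension is given by (\ref{eqn_GW}).
\end{proof}

\section{Applications}\label{sec_applications}

It remains to check positivity in the cases of interest. Let $F$ be an imaginary CM field, and take $K = F^+$ and $G = \cG_n$. Suppose that $\rbar^{-1}(\cG_n^\circ(k)) = G_F$, and that $\rbar$ has multiplier $\overline{\epsilon}^{1-n}\delta_{F/F^+}^n$. Write $\rhobar$ for the associated representation of $G_F$. We refer to this as the \emph{unitary case}. For each real place $v$ we then have \cite[Lemma 2.1.3]{CHT08}
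\begin{equation}\label{eqn_odd}
\dim_k H^0(K_v,M) = n(n-1)/2.
\end{equation}
If $v$ splits in $F$, then liftings at $v$ are the same as liftings of $\rhobar|_{G_{F_\wv}}$ with fixed determinant. We use two local problems at such places.

Let $v | l$. We say that $\rhobar$ is \emph{generic ordinary} at $v$ if $\rhobar|_{G_{F_\wv}}$ is given with a stable full flag whose characters $\overline{\psi}_i$ are distinct and satisfy $\overline{\psi}_i \neq \overline{\epsilon}\,\overline{\psi}_j$ for all $i,j$. Let $\frb \subset M$ be the stabiliser of the flag. Then $H^0(K_v, M/\frb) = 0$ and $H^2(K_v, \frb) = 0$. The first equality shows that a lifting preserves at most one lift of the flag, and that the existence of one is a closed condition. The second shows that this condition is smooth. We call such liftings \emph{ordinary}. We have $\cL_v = H^1(K_v,\frb)$, and
\begin{equation}\label{eqn_ordinary}
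\dim_k \cL_v - \dim_k H^0(K_v,M) = [K_v:\bbQ_l]\dim_k \frb.
\end{equation}

Let $v \nmid l$, and suppose that $q_v$ has order at least $n$ modulo $l$; in particular $l > n$. Suppose that $\rhobar$ and $\tau$ are unramified at $v$, and that an arithmetic Frobenius element acts by $\overline{\alpha}\operatorname{diag}(q_v^{n-1}, \dots, q_v, 1)$ in some basis. A lifting is \emph{Steinberg} if it is conjugate to one in which this element and a generator of tame inertia act by
\[ \alpha \operatorname{diag}(q_v^{n-1}, \dots, q_v, 1) \quad\text{and}\quad \exp\Bigl(\sum_{i=1}^{n-1} x_iE_{i,i+1}\Bigr). \]
Here $\alpha$ is determined by $\tau$ and the $x_i$ are free, so this is a smooth problem. Its tangent space $\cL_v$ has a basis consisting of one ramified class in each line $kE_{i,i+1}$.

\begin{proof}[Proof of Theorem \ref{thm_intro_families}]
The space in the statement is the spectrum of the ring $R_L^{\mathrm{ord}}$ classifying deformations of $\rbar|_{G_{L^+}}$ which are unramified outside $S$, have the given multiplier, and are ordinary above $l$. The determinant is not fixed.

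Let $r$ and $r'$ extend $\rho$ and $\rho'$. By Schur's lemma, after conjugating by a scalar we can assume that they have the same reduction $\rbar$. Choose $\cO$ large enough that everything is defined over it, with $k_0 \subset k$. Let $T$ be the set of prime-to-$l$ places in $S$, and add the archimedean places to $S$. We can assume that for $v \in T$ the component in hypothesis (4) is given by an $\cO$-flat, geometrically integral quotient $C_v$ of the lifting ring.

Let $\eta$ be the residually trivial character with $\eta^n = \det\rho'/\det\rho$. Then $\eta\eta^c = 1$. So $\rho' \otimes \eta^{-1}$ also extends to a lifting $r''$ of $\rbar$. Since $l \nmid 2n$, after conjugating by a scalar we can assume that $r$ and $r''$ have the same image $\tau$ in $\cG_n/\SL_n$. Together with the ordinary conditions above $l$, this defines a problem $\cS$.

The subspace $N = \frsl_n(k_0)$ of $M$ is stable under $G_K$, because the pairing on $\rhobar$ is a scalar multiple of one defined over $k_0$. As an $\bbF_l[\SL_n(k_0)]$-module it is simple, with endomorphism field $k_0$. Indeed, it is absolutely irreducible over $k_0$, and its Frobenius twists are pairwise non-isomorphic by Steinberg's theorem. The residual flags are determined by their characters, so they are defined over $k_0$. Thus $M = N \otimes_{k_0} k$, compatibly with the local conditions. By (\ref{eqn_odd}) and (\ref{eqn_ordinary}),
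\[ \chi(N)/[k_0:\bbF_l] \geq (n-1)[K:\bbQ] - (n^2-1)|T|. \]
By the Grunwald--Wang theorem, $K$ has a totally real cyclic extension of any large prime degree in which the $l$-adic places split and the places of $T$ are inert. After this base change the right-hand side is positive, so $M$ is positive.

Let $K'$ be given by Theorem \ref{thm_main}, and set $L = FK'$. Let $A$ be the completed tensor product over $\cO$ of one copy of $C_v$ for each place of $K'$ above each $v \in T$. A completed tensor product of $\cO$-flat, geometrically integral rings is a domain \cite[Lemma 3.3]{BLGHT11}, so $A$ is a domain. Twist the universal lifting over each $C_v$ so that its determinant is $\det\rho$, and restrict to the places of $K'$. This defines a map $R'_\loc \to A$.

By Theorem \ref{thm_main}(2), the ring $I = R' \widehat{\otimes}_{R'_\loc} A$ is a domain. With suitable framings, both $r|_{G_{K'}}$ and $r''|_{G_{K'}}$ define $\cO$-points of $I$.

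Let $\Theta$ be the Galois group of the maximal abelian pro-$l$ extension of $L$ which is unramified outside $S$ and on whose Galois group complex conjugation acts by $-1$. Write $\Theta = \Theta_0 \times \Theta_{\mathrm{tors}}$. Let $\theta$ be the character which is trivial on $\Theta_0$ and equal to $\eta^{-1}$ on $\Theta_{\mathrm{tors}}$. Twisting the deformation over $I$ by the universal character of $\Theta/\Theta_{\mathrm{tors}}$ gives a homomorphism
\[ R_L^{\mathrm{ord}} \to I\llbracket \Theta/\Theta_{\mathrm{tors}}\rrbracket, \]
whose target is a domain. The points corresponding to $\rho|_{G_L}$ and to $\rho'|_{G_L} \otimes \theta = (\rho' \otimes \eta^{-1})|_{G_L} \otimes \eta\theta$ both factor through it. They therefore lie on a common irreducible component.
\end{proof}

We finish with the precise form of Theorem \ref{thm_intro_factorial}. In the unitary case, suppose that $\rbar = \bigoplus_{i=1}^d \rbar_i$, with each $\rhobar_i$ absolutely irreducible of dimension $n_i$, as in \cite{ANT20}. For $i < j$, let
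\[ M_{ij} = \Hom(\rhobar_i,\rhobar_j) \oplus \Hom(\rhobar_j,\rhobar_i), \]
a $G_{F^+}$-submodule of $M$. We say that a Steinberg place \emph{links} $i$ and $j$ if one of the lines $kE_{a,a+1}$ at that place lies in $M_{ij}$.

\begin{theorem}\label{thm_factorial}
Let $\cS$ be as in \S\ref{sec_deformations}, with $T$ empty. Suppose that one of the following holds.
\begin{enumerate}
\item We are in the unitary case, and $\SL_n(k) \subset \rhobar(G_F)$. The $l$-adic places split in $F$, the representation $\rhobar$ is generic ordinary there, and $\cD_v$ is the ordinary problem. At the other finite places of $S$ we have $\dim_k \cL_v \geq \dim_k H^0(K_v,M)$, as for minimally ramified liftings.
\item We are in the unitary case, with $\rbar = \bigoplus_{i=1}^d \rbar_i$, $d \geq 2$, and the same conditions above $l$. The other finite places of $S$ carry the Steinberg problem, there are fewer than $[F^+:\bbQ]$ of them, and each pair $i < j$ is linked by one of them. The modules $\ad^0\rbar_i$ (for $n_i > 1$) and $M_{ij}$ are pairwise non-isomorphic simple $\bbF_l[G_{F^+}]$-modules, with endomorphism field $k$.
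\item $K$ is any number field, $G = \GL_n$, and $M$ is semisimple. If $K$ is totally real, then each simple constituent of $M$ is acted on non-trivially by some complex conjugation. At each finite place $v \in S$ we have $H^2(K_v,M) = 0$, and $\cD_v$ consists of all liftings.
\end{enumerate}
Then for every $c \geq 3$ there is a good extension $K'/K$ such that $R_{\cS_{K'}}$ and $R_{\cS_{K'}} \otimes_\cO k$ are unique factorisation domains, regular in codimension $c$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm_main}, it is enough to show that $M$ is positive. For a $k$-linear module, write $\chi_k = \chi/[k:\bbF_l]$.

In case (1), $M$ is simple with endomorphism field $k$. By (\ref{eqn_odd}) and (\ref{eqn_ordinary}), we have $\chi_k(M) \geq (n-1)[F^+:\bbQ]$.

In case (2) we have $l > n$, so
\[ M = \bigoplus_i \ad^0\rbar_i \,\oplus\, \bigoplus_{i<j} M_{ij} \,\oplus\, k(\delta_{F/F^+})^{d-1}. \]
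Each residual flag is determined by its characters, so it is stable under the block scalar matrices. Hence $\frb$ is the direct sum of its intersections with the displayed summands, and it contains the last summand. The Steinberg conditions decompose in the same way.

Let $b$ be the number of Steinberg places. Applying (\ref{eqn_odd}) and (\ref{eqn_ordinary}) to the diagonal blocks gives
\[ \chi_k(\ad^0\rbar_i) \geq (n_i - 1)([F^+:\bbQ] - b), \]
which is positive when $n_i > 1$. The last summand is a sum of copies of $\bbF_l(\delta_{F/F^+})$, with the full local condition above $l$ and the zero condition at the Steinberg places. This module has $\chi = [F^+:\bbQ] - b > 0$.

For $M_{ij}$, both $\frb \cap M_{ij}$ and the invariants of a complex conjugation have dimension $n_in_j$. So the $l$-adic and archimedean contributions cancel. At a Steinberg place $M_{ij}$ has no invariants, and a place which links $i$ and $j$ contributes at least $1$. Thus $\chi_k(M_{ij}) > 0$.

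In case (3), give each simple constituent $N$ of $M$ the full local conditions. The local Euler characteristic formula gives
\[ \chi(N) = [K:\bbQ]\dim N - \sum_{v | \infty} \dim H^0(K_v,N), \]
which is positive by hypothesis. This completes the proof.
\end{proof}

\end{document}
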